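# Breaking the $n^{3/2}$ barrier for kings, and optimal exponents for imprecise maximum finding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that finds a king in an $n$-vertex tournament with $n^{7/5+o(1)}$ queries, improving the $O(n^{3/2})$ bound of Shen, Sheng and Wu (2003). The same bound follows for finding a maximum with the optimal error 2 from imprecise comparisons. For every fixed error $k\ge3$, we show that $\widetilde O(n^{1+1/(2^k-1)})$ comparisons suffice. This matches the lower bound of Ajtai, Feldman, Hassidim and Nelson up to polylogarithmic factors.

## 1. Introduction

In the model of Ajtai, Feldman, Hassidim and Nelson [2], $n$ elements have unknown real values. A comparison is answered correctly if the two values differ by more than 1, and adversarially otherwise. An algorithm has *error $k$* if its output always has value within $k$ of the maximum.

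A *$k$-king* of a tournament is a vertex that reaches every vertex by a directed path of length at most $k$. A *king* is a 2-king. Let $D_k(n)$ be the number of arc queries that a deterministic algorithm needs to find a $k$-king in tournaments with at most $n$ vertices. If no comparison is repeated, the comparator's answers are consistent with a tournament, and the value increases by at most 1 along each arc. Hence $D_k(n)$ comparisons suffice for error $k$.

### Previous results

Shen, Sheng and Wu [6] proved
$$\Omega(n^{4/3})\le D_2(n)\le O(n^{3/2}).$$
Ajtai et al. [2] proved that deterministic maximum finding with error $k\ge2$ requires $\Omega(n^{1+1/(2^k-1)})$ comparisons and can be done with $O(n^{1+1/(3\cdot2^{k-2}-1)})$. The gap is their first open problem.

As of November 2026, neither bound for $k=2$ had been improved [4]. I know of no improvement for $k\ge3$ either.

There has been progress on finding a vertex that reaches a constant fraction of the vertices within two steps:

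- Biswas, Jayapaul, Raman and Satti [3] obtained the fraction $1/2$ with $O(n^{4/3})$ queries.
- Lachish, Reidl and Trehan [5] obtained $1/2+2/17$ with $\widetilde O(n^{4/3})$ queries.
- Ismaili Alaoui, Lachish and Mande [4] obtained $1-\varepsilon$, for every fixed $\varepsilon>0$, with $O_\varepsilon(n^{4/3})$ queries. Their proof uses a sparse regularity lemma.

### New results

Write $\Psi$ for any factor of the form $\exp(O(\sqrt{\ln n\,\ln\ln n}))=n^{o(1)}$. The notation $\widetilde O$ hides polylogarithmic factors.

**Theorem 1.** $D_2(n)\le \Psi\, n^{7/5}$.

**Theorem 2.** For every fixed $k\ge3$, $D_k(n)=\widetilde O(n^{1+1/(2^k-1)})$. By the lower bound of [2], this is tight up to polylogarithmic factors, both for $k$-kings and for maximum finding with error $k$.

The exponents of $n$ compare as follows.

| Error | Lower bound | Previous upper bound | This paper |
|---|---|---|---|
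| 2 | $4/3$ | $3/2$ | $7/5$ |
| 3 | $8/7$ | $6/5$ | $8/7$ |
| 4 | $16/15$ | $12/11$ | $16/15$ |

Theorem 1 follows from a result on approximate kings in which the uncovered fraction may be polynomially small. Write $x\succeq y$ if $x=y$ or $x$ beats $y$.

**Theorem 3.** Let $n^{4/5}\le u<n$. With $\Psi\, n^{5/3}u^{-1/3}$ queries, a deterministic algorithm finds a vertex $c$ and sets $S,U$ such that:

- $c\succeq v$ for every $v\in S$;
- every vertex outside $U$ is beaten by a vertex of $S$;
- $|U|\le u$ and $|S|\le\Psi\,(nu)^{1/3}$.

Only queries are counted. The algorithms find certain auxiliary objects by exhaustive search, and I do not claim polynomial running time. For $k=2$, the gap between the exponents $4/3$ and $7/5$ remains open.

### Method

As in [4, 5], we first query a sparse pseudorandom graph. Each candidate $c$ then keeps a set $S_c$ of vertices it has beaten, and the set of vertices not yet dominated by $S_c$ in that graph. We compare two candidates only when *either* outcome substantially shrinks the winner's undominated set. This keeps every $S_c$ small, which in turn lets us restrict the candidates to a small sample.

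The main work is to show that such a pair of candidates always exists (Proposition 6). For point masses, that proposition is essentially the two-tournament theorem of Afek, Gafni and Linial [1], which is also used in [4]. We need a version for arbitrary distributions that loses only a factor $n^{o(1)}$.

## 2. Preliminaries

We assume throughout that $n$ is sufficiently large. For a matrix $A$ and measures $\mu,\nu$, write $A(x,\nu)=\sum_yA(x,y)\nu(y)$, and define $A(\mu,y)$ and $A(\mu,\nu)$ similarly.

We use two Chernoff bounds for a sum $\xi$ of independent indicators:
$$\Pr[\xi\le \mathbb E\xi/2]\le e^{-\mathbb E\xi/8},\qquad \Pr[\xi\ge4m]\le e^{-m}\quad\text{for }m\ge\mathbb E\xi .$$
We also use Pinsker's inequality, the minimax theorem for finite games, and Kakutani's theorem. The last states that a correspondence from a nonempty compact convex subset of $\mathbb R^d$ to itself, with closed graph and nonempty convex values, has a fixed point.

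The first lemma is the standard $\varepsilon$-net bound.

**Lemma 4.** Suppose at most $n$ subsets of a finite probability space each have measure greater than $\varepsilon$. For every integer $N\ge(\ln n)/\varepsilon$, some set of at most $N$ points meets them all.

*Proof.* A sample of $N$ independent points misses a given subset with probability less than $e^{-\varepsilon N}\le1/n$. ∎

The second extends an observation used in [6].

**Lemma 5.** Let $k\ge2$. Suppose we know $c,S,U$ such that $c\succeq v$ for all $v\in S$, and every vertex outside $U$ is reachable from $S$ in at most $k-1$ steps. Then $|S||U|+D_2(|U|)$ further queries suffice to find a $k$-king.

*Proof.* Query all pairs between $S$ and $U$. Let $U^*$ consist of the vertices of $U\setminus S$ that beat all of $S$. Every vertex outside $U^*$ is reachable from $S$ in at most $k-1$ steps. If $U^*$ is empty, then $c$ is a $k$-king. Otherwise any king of the subtournament on $U^*$ is a $k$-king, because it beats all of $S$. ∎

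## 3. The main combinatorial statement

Call a matrix $B\in\{0,1\}^{X\times X}$ *total* if $B(x,y)+B(y,x)\ge1$ for all $x,y$. In particular, $B(x,x)=1$.

**Proposition 6.** There is $\gamma=\gamma(n)\in(0,1)$, with $1/\gamma\le\Psi$, for which the following holds. Let $1\le|X|\le n$, let $B$ be a total matrix on $X$, and let $M_x$ be a probability distribution on $X$ for each $x\in X$. Then there are $x,y\in X$, possibly equal, with
$$B(x,M_y)>\gamma\quad\text{and}\quad B(y,M_x)>\gamma .$$

The proof has two parts. Lemma 7 turns a counterexample into a polynomially long chain of approximate reductions from an all-ones matrix to an all-zeros matrix. Lemma 8 shows that the error grows very slowly along such a chain.

### 3.1 Steering a Markov chain

Put
$$J=\lfloor8\ln n\rfloor+1,\qquad L=2^J\le n^6,\qquad N_0=\lceil16J\ln n\rceil,\qquad \eta=\frac1{2JN_0}.$$

**Lemma 7.** Let $X,B,M$ be as in Proposition 6. There are $c\in X$, an integer $1\le t\le L$, and nonempty sets $W_0,\dots,W_t\subseteq X$ such that
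$$W_0=\{c\},\qquad W_t=\{z:B(c,z)=1\},$$
and $M_x(W_{i+1})>\eta$ whenever $i<t$ and $x\in W_i$.

*Proof.* For $v\in X$, define
$$R_0(v)=\{z:B(v,z)=1\},\qquad R_{i+1}(v)=\{x:M_x(R_i(v))>\eta\}.$$
If $c\in R_t(c)$ for some $c$ and some $1\le t\le L$, take $W_i=R_{t-i}(c)$ for $i\ge1$. So suppose that
$$v\notin R_t(v)\qquad\text{for all }v\in X\text{ and }1\le t\le L. \tag{1}$$
We construct a sequence $x_0,\dots,x_L$ that contradicts $|X|\le n$.

*Weights on pairs.* For $0\le j\le J$, partition $\{0,\dots,L-1\}$ into consecutive *blocks* of size $2^j$. Define a distribution $w$ on pairs $s<t$ as follows. Choose $j\in\{1,\dots,J\}$ uniformly, and then a uniform block of size $2^j$. Choose $s$ and $t$ independently and uniformly from its left and right halves, respectively. We will ensure that
$$\mathbb E_{(s,t)\sim w}B(x_s,x_t)\le1/8. \tag{2}$$

For $s\le r\le t$, call $(s,t)$ *alive at time $r$* if $x_r\notin R_{t-r}(x_s)$. Three facts follow from (1) and the definitions.

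- The pair is alive at time $s$.
- It is alive at time $t$ exactly when $B(x_s,x_t)=0$.
- If it is alive at time $r<t$, then the choices of $x_{r+1}$ that do not keep it alive have $M_{x_r}$-measure at most $\eta$.

A *dyadic interval* is an interval $[i2^j,(i+1)2^j]\subseteq[0,L]$ with $0\le j<J$. Each $[s,t]$ is a concatenation of at most $2J$ dyadic intervals. Fix such a decomposition, and say that $(s,t)$ *uses* these intervals.

*Construction.* Choose $x_0$ arbitrarily. Once $x_0,\dots,x_a$ have been chosen, do the following for each dyadic interval $I=[a,b]$ starting at $a$.

Let $\mathcal A_I$ be the set of pairs that use $I$ and are alive at time $a$. All these pairs have $s\le a$, so $x_s$ is already defined. For $z\in X$, put
$$\mathcal K_{I,z}=\{(s,t)\in\mathcal A_I: z\in R_{t-b}(x_s)\}.$$
These are the pairs of $\mathcal A_I$ that would not be alive at time $b$ if $x_b=z$. By Lemma 4, choose at most $N_0$ pairs of $\mathcal A_I$ that meet every $\mathcal K_{I,z}$ of weight greater than $w(\mathcal A_I)/(16J)$. Call the chosen pairs *protected during $I$*.

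The step from $r$ to $r+1$ lies in $J$ dyadic intervals, so at most $JN_0$ pairs are protected during that step. Inductively, they are all alive at time $r$. Since $JN_0\eta<1$, we can choose $x_{r+1}$ to keep them all alive. This defines the sequence.

For $I=[a,b]$, the set $\mathcal K_{I,x_b}$ contains no pair protected during $I$. Its weight is therefore at most $w(\mathcal A_I)/(16J)$. A pair that is not alive at time $t$ belongs to $\mathcal K_{I,x_b}$ for some interval $I=[a,b]$ that it uses. Since $\sum_Iw(\mathcal A_I)\le2J$, inequality (2) follows.

*The contradiction.* For a block of size at least 2, let $\lambda,\lambda'$ be the empirical distributions of the $x_i$ on its left and right halves. Let $\sigma=\min(\lambda,\lambda')$ pointwise, and let $\omega$ be the total mass of $\sigma$. Since $B$ is total,
$$B(\lambda,\lambda')\ge B(\sigma,\sigma)\ge\omega^2/2 .$$
Choose the block at random as in the definition of $w$. Then (2) gives $\mathbb E\omega^2\le1/4$, so $\mathbb E\omega\le1/2$.

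Both $\lambda$ and $\lambda'$ have total variation distance $(1-\omega)/2$ from $\bar\lambda=(\lambda+\lambda')/2$. With entropy $\mathrm H$ measured in nats, Pinsker's inequality gives
$$\mathrm H(\bar\lambda)-\frac{\mathrm H(\lambda)+\mathrm H(\lambda')}2=\frac{\mathrm{KL}(\lambda\|\bar\lambda)+\mathrm{KL}(\lambda'\|\bar\lambda)}2\ge\frac{(1-\omega)^2}2 .$$
Average over the blocks of each size and sum over the $J$ sizes. The left side telescopes to the entropy of the empirical distribution of $x_0,\dots,x_{L-1}$, which is at most $\ln n$. By convexity, the right side sums to at least $J/8>\ln n$. This is a contradiction. ∎

### 3.2 Composing approximate reductions

Let $A\in\{0,1\}^{X\times Y}$ and $A'\in\{0,1\}^{X'\times Y'}$ have nonempty index sets. A *$\delta$-reduction* from $A$ to $A'$ consists of a distribution $P_x$ on $X'$ for each $x\in X$, and a distribution $Q_y$ on $Y$ for each $y\in Y'$, such that
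$$\min\{A(x,Q_y),\ 1-A'(P_x,y)\}\le\delta\qquad\text{for all }x\in X,\ y\in Y'.$$
Rows move forward and columns move backward. This is a randomized analogue of the reductions between games used by Skelley and Thapen [7].

For $\delta<1$, there is no $\delta$-reduction from an all-ones matrix to an all-zeros matrix. The point of the next lemma is that its loss does not depend on the length of the chain.

**Lemma 8.** Let $A_0,\dots,A_K$ be Boolean matrices, each with at most $n$ rows and at most $n$ columns, where $K\ge1$. Let $1/n\le\delta\le1/(32K\ln n)$. If each $A_{i-1}$ has a $\delta$-reduction to $A_i$, then $A_0$ has a $\Lambda\delta$-reduction to $A_K$, where $\Lambda=128\ln^2n$.

*Proof.* Let $A_i$ be indexed by $X_i\times Y_i$, and let $(P^i,Q^i)$ be the reduction from $A_{i-1}$ to $A_i$. Put
$$N=\left\lfloor\frac1{16\delta\ln n}\right\rfloor,\qquad\varepsilon=\frac{\ln n}N .$$
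Then $2\le N\le n$ and $\varepsilon\le32\delta\ln^2n$.

At step $i$, call $(x,y)\in X_{i-1}\times Y_i$ a *row pair* if $1-A_i(P^i_x,y)\le\delta$. Otherwise call it a *column pair*, in which case $A_{i-1}(x,Q^i_y)\le\delta$.

A *row path* is any $\mathbf x\in X_0\times\dots\times X_K$. A *column path* is any $\mathbf y\in Y_0\times\dots\times Y_K$. We say that:

- $\mathbf x$ *errs against* $\mathbf y$ at step $i$ if $(x_{i-1},y_i)$ is a row pair and $A_i(x_i,y_i)=0$;
- $\mathbf y$ *errs against* $\mathbf x$ at step $i$ if $(x_{i-1},y_i)$ is a column pair and $A_{i-1}(x_{i-1},y_{i-1})=1$.

A path *errs* if it errs at some step. If $A_0(x_0,y_0)=1$ and $A_K(x_K,y_K)=0$, then $A_i(x_i,y_i)$ drops from 1 to 0 at some step. At that step, one of the two paths errs against the other.

**Claim A.** Let $a\in X_0$, and let $\nu_1,\dots,\nu_N$ be distributions on column paths. There is a row path starting at $a$ that, for every $j$, errs against $\mathbf y\sim\nu_j$ with probability at most $1/4$.

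*Proof of Claim A.* Put $\tau=2N\delta$. We build the path one step at a time. Given $x_{i-1}$, let $\ell_j(z)$ be the probability of erring against $\mathbf y\sim\nu_j$ at step $i$ if we choose $x_i=z$.

For $z\sim P^i_{x_{i-1}}$, the definition of a row pair gives $\mathbb E\ell_j(z)\le\delta$. By Markov's inequality, $\sum_j\ell_j(z)\le\tau$ with probability at least $1/2$. Condition on this event. Then $\mathbb E\ell_j(z)\le2\delta$, and the inequality $e^v\le1+2v$ on $[0,1]$ gives
$$\mathbb E\,e^{\ell_j(z)/\tau}\le e^{4\delta/\tau}.$$

Let $F_j$ be the sum of the values $\ell_j$ incurred so far. By the last inequality, we can choose each $x_i$ so that $\sum_je^{F_j/\tau}$ grows by a factor of at most $e^{4\delta/\tau}$. This sum starts at $N$, so at the end
$$F_j\le\tau\ln N+4K\delta\le\tfrac18+\tfrac18$$
for every $j$. A union bound over the steps proves the claim. □

**Claim B.** Let $a\in X_0$, and let $\nu_b$ be a distribution on column paths for each $b\in Y_K$. Call $z\in X_K$ *good for $b$* if some row path from $a$ to $z$ errs against $\mathbf y\sim\nu_b$ with probability at most $1/4$. There is a distribution on $X_K$ under which, for every $b$, the point $z$ is good for $b$ with probability at least $1-\varepsilon$.

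*Proof of Claim B.* Suppose not. By the minimax theorem, there is a distribution on $Y_K$ under which every set $\{b:z\text{ is not good for }b\}$ has measure greater than $\varepsilon$. There are at most $n$ such sets, one for each $z$. By Lemma 4, some $N$ columns meet them all. But Claim A gives an endpoint that is good for all these $N$ columns. □

*The fixed point.* A *row strategy* $\mu$ assigns to each $(a,b)\in X_0\times Y_K$ a distribution $\mu_{ab}$ on row paths with $x_0=a$. We require that the law $P^*_a$ of $x_K$ does not depend on $b$. Similarly, a *column strategy* $\nu$ assigns to each $(a,b)$ a distribution $\nu_{ab}$ on column paths with $y_K=b$. We require that the law $Q^*_b$ of $y_0$ does not depend on $a$. Each set of strategies is a nonempty compact polytope.

Given $\mu$ and $\nu$, put
$$\alpha_{ab}=1-A_K(P^*_a,b),\qquad\beta_{ab}=A_0(a,Q^*_b).$$
Draw $\mathbf x\sim\mu_{ab}$ and $\mathbf y\sim\nu_{ab}$ independently. Let $\mathcal E$ be the event that $A_K(x_K,b)=0$ and $A_0(a,y_0)=1$. Let $r_{ab}$ be the probability that $\mathcal E$ occurs and $\mathbf x$ errs against $\mathbf y$. Let $r'_{ab}$ be the probability that $\mathcal E$ occurs and $\mathbf y$ errs against $\mathbf x$. On $\mathcal E$ one of the paths errs, so
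$$\alpha_{ab}\beta_{ab}\le r_{ab}+r'_{ab}. \tag{3}$$

We claim that for every $\nu$ there is a $\mu$ with
$$r_{ab}\le\beta_{ab}(\alpha_{ab}/4+\varepsilon)\qquad\text{for all }a,b. \tag{4}$$
Fix $a$. Apply Claim B to the distributions $\nu_{ab}$ conditioned on $A_0(a,y_0)=1$, using an arbitrary distribution when $\beta_{ab}=0$. Let $P^*_a$ be the resulting distribution on $X_K$.

To sample from $\mu_{ab}$, first draw $z\sim P^*_a$. If $z$ is good for $b$, take a path that witnesses this. Otherwise take any path from $a$ to $z$. Good endpoints with $A_K(z,b)=0$ contribute at most $\beta_{ab}\alpha_{ab}/4$ to $r_{ab}$. Endpoints that are not good contribute at most $\beta_{ab}\varepsilon$. This proves (4).

The same argument applies to column paths, built from step $K$ down to step 1. So for every $\mu$ there is a $\nu$ with
$$r'_{ab}\le\alpha_{ab}(\beta_{ab}/4+\varepsilon)\qquad\text{for all }a,b. \tag{5}$$

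Both sides of (4) and (5) are continuous in $(\mu,\nu)$, and affine in each strategy when the other is fixed. Hence the correspondence
$$(\mu,\nu)\mapsto\{\mu':(\mu',\nu)\text{ satisfies (4)}\}\times\{\nu':(\mu,\nu')\text{ satisfies (5)}\}$$
has closed graph and nonempty convex values. By Kakutani's theorem, some pair $(\mu,\nu)$ satisfies both (4) and (5).

For this pair, (3) gives $\alpha_{ab}\beta_{ab}\le2\varepsilon(\alpha_{ab}+\beta_{ab})$. Therefore
$$\min\{\alpha_{ab},\beta_{ab}\}\le4\varepsilon\le\Lambda\delta\qquad\text{for all }a,b.$$
Thus $(P^*,Q^*)$ is the required reduction. ∎

### 3.3 Proof of Proposition 6

Put
$$K=\left\lceil e^{\sqrt{\ln n\ln\ln n}}\right\rceil,\qquad m=\left\lceil\frac{6\ln n}{\ln K}\right\rceil,\qquad\delta_0=\frac{\Lambda^{-m}}{32K\ln n},\qquad\gamma=\eta\delta_0 .$$
Then $1/\gamma\le\Psi$, and in particular $\delta_0\ge1/n$.

Suppose that for all $x,y\in X$,
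$$B(x,M_y)\le\gamma\quad\text{or}\quad B(y,M_x)\le\gamma. \tag{6}$$
Take $c$ and $W_0,\dots,W_t$ from Lemma 7. For $i<t$, let $A_i$ be the restriction of $B$ to $W_i\times W_{t-i}$. Let $A_t$ be the all-zeros matrix on $W_t\times W_0$. Note that $A_0$ is an all-ones matrix.

We show that each $A_i$ with $i<t$ has a $\delta_0$-reduction to $A_{i+1}$. For $x\in W_i$, let $P_x$ be $M_x$ conditioned on $W_{i+1}$. For $y\in W_{t-i-1}$, let $Q_y$ be $M_y$ conditioned on $W_{t-i}$. Both conditioning events have probability greater than $\eta$. Consider the two cases of (6).

- If $B(x,M_y)\le\gamma$, then $A_i(x,Q_y)\le\gamma/\eta=\delta_0$.
- Suppose $B(y,M_x)\le\gamma$. Then $i+1<t$, since otherwise $y=c$ and $B(c,M_x)=M_x(W_t)>\eta>\gamma$. As $B$ is total, $1-A_{i+1}(P_x,y)\le B(y,P_x)\le\delta_0$.

We now have a chain of $t\le n^6\le K^m$ reductions. Split it into consecutive groups of at most $K$ reductions, apply Lemma 8 to each group, and repeat. After $j\le m$ rounds, the chain has length at most $K^{m-j}$ and error $\Lambda^j\delta_0\le1/(32K\ln n)$. So Lemma 8 applies in every round.

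After $m$ rounds we have a single reduction, with error less than 1, from an all-ones matrix to an all-zeros matrix. This is impossible. ∎

## 4. Finding a king

We first prove Theorem 3. Let $V$ be the vertex set and let $\gamma$ be as in Proposition 6. Put
$$p=(nu)^{-1/3},\qquad\theta=\frac{\gamma p}{128},\qquad s=\left\lceil\frac{\ln n}\theta\right\rceil,\qquad\rho=\frac{24s\ln n}{\gamma u}.$$
Since $pu\ge n^{1/5}$ and $1/\gamma=n^{o(1)}$, we have
$$\rho\le1\qquad\text{and}\qquad\frac{\gamma u}8\ge z_0:=\frac{128\ln n}p. \tag{7}$$

### Step 1: query a sparse graph

For sets $X,Y\subseteq V$, not necessarily disjoint, say that an edge *joins* them if it has the form $\{x,y\}$ with $x\in X$ and $y\in Y$.

**Lemma 9.** There is a graph $G$ on $V$ with at most $pn^2$ edges in which any two sets $X,Y$ of size at least $z_0$ are joined by at least $p|X||Y|/8$ edges.

*Proof.* Include each edge independently with probability $p$. At least $(|X||Y|-|X\cap Y|)/2\ge|X||Y|/4$ potential edges join $X$ and $Y$. So the condition fails for $X,Y$ with probability at most
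$$e^{-p|X||Y|/32}\le e^{-pz_0(|X|+|Y|)/64}=n^{-2(|X|+|Y|)}.$$
These probabilities sum to $o(1)$. By Markov's inequality, there are more than $pn^2$ edges with probability at most $1/2$. ∎

Fix such a graph $G$ and query all its edges. Let $\Gamma(v)$ be the set of neighbours of $v$ in $G$ that $v$ beats. For $S\subseteq V$, put
$$U(S)=V\setminus\bigcup_{v\in S}\Gamma(v).$$
Call $v$ *useful for $S$* if $|\Gamma(v)\cap U(S)|\ge\theta|U(S)|$. Define
$$\mathcal S=\{S\subseteq V:|S|\le s,\ |U(S)|>u\},$$
$$Z(S,S')=\{v\in U(S'):v\text{ is not useful for }S\}.$$
All these objects are determined by the answers in Step 1.

**Lemma 10.** For all $S,S'\in\mathcal S$, either $|Z(S,S')|\le\frac\gamma8|U(S')|$ or $|Z(S',S)|\le\frac\gamma8|U(S)|$.

*Proof.* Suppose both inequalities fail. Put $X=Z(S',S)\subseteq U(S)$ and $Y=Z(S,S')\subseteq U(S')$. By (7), both sets have size at least $z_0$. No $y\in Y$ is useful for $S$, so
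$$|\Gamma(y)\cap X|<\theta|U(S)|<\frac{8\theta}\gamma|X|=\frac{p|X|}{16}.$$
Similarly, $|\Gamma(x)\cap Y|<p|Y|/16$ for every $x\in X$. Each edge joining $X$ and $Y$ is oriented in one of the two directions, so there are fewer than $p|X||Y|/8$ such edges. This contradicts Lemma 9. ∎

### Step 2: choose the candidates

**Lemma 11.** There is $H\subseteq V$ with $|H|\le2\rho n$ that meets $U(S)$ for every $S\in\mathcal S$ and satisfies
$$\min\left\{\frac{|H\cap Z(S,S')|}{|H\cap U(S')|},\ \frac{|H\cap Z(S',S)|}{|H\cap U(S)|}\right\}\le\gamma\qquad\text{for all }S,S'\in\mathcal S. \tag{8}$$

*Proof.* Include each vertex independently with probability $\rho$. We require that:

- $|H\cap U(S)|\ge\rho|U(S)|/2$ for every $S\in\mathcal S$;
- $|H\cap Z(S,S')|\le\gamma\rho|U(S')|/2$ for all $S,S'\in\mathcal S$ with $|Z(S,S')|\le\gamma|U(S')|/8$.

By the Chernoff bounds, each requirement fails with probability at most $e^{-\gamma\rho u/8}=n^{-3s}$. There are at most $2(n+1)^{2s}$ requirements, so they all hold with probability $1-o(1)$. Together with Lemma 10, they imply (8). Finally, $|H|\le2\rho n$ with probability at least $1/2$. ∎

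The algorithm takes the lexicographically first such $H$. This needs no queries. The set $H$ is nonempty because $\varnothing\in\mathcal S$.

### Step 3: compare mutually useful candidates

Initially, $S_c=\varnothing$ for every $c\in H$. While $|U(S_c)|>u$ for all $c\in H$, repeat the following.

1. Choose $c,h\in H$, possibly equal, such that $h$ is useful for $S_c$ and $c$ is useful for $S_h$.
2. If $c=h$, add $c$ to $S_c$. Otherwise query the pair, unless its orientation is already known, and add the loser to the winner's set.

When the loop ends, output a vertex $c$ with $|U(S_c)|\le u$, together with $S=S_c$ and $U=U(S_c)$.

*The sets stay small.* At all times, $c\succeq v$ for every $v\in S_c$. Each addition to $S_c$ multiplies $|U(S_c)|$ by at most $1-\theta$, so
$$|U(S_c)|\le ne^{-\theta|S_c|}.$$
At the start of any iteration we therefore have $|S_c|<(\ln n)/\theta\le s$, and so $S_c\in\mathcal S$, for every $c$. It follows that there are at most $s|H|$ iterations and that the output has $|S|\le s$.

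*The required pair exists.* At the start of an iteration, define a matrix $B$ on $H$ by setting $B(c,h)=1$ exactly when $h$ is not useful for $S_c$. If there is no mutually useful pair, then $B$ is total.

Let $M_c$ be the uniform distribution on the nonempty set $H\cap U(S_c)$. Then
$$B(c,M_h)=\frac{|H\cap Z(S_c,S_h)|}{|H\cap U(S_h)|}.$$
By (8), $\min\{B(c,M_h),B(h,M_c)\}\le\gamma$ for all $c,h\in H$. This contradicts Proposition 6. Since (8) covers every pair of sets in $\mathcal S$, the argument holds whatever answers were received in Step 3.

*Cost.* We have $s\le\Psi/p=\Psi\,(nu)^{1/3}$. The total number of queries is at most
$$pn^2+2\rho ns=pn^2+O\!\left(\frac{n\ln^3n}{\gamma^3p^2u}\right)\le\Psi\,n^{5/3}u^{-1/3}.$$
This proves Theorem 3. ∎

**Proof of Theorem 1.** Apply Theorem 3 with $u=n^{4/5}$. It uses $\Psi n^{7/5}$ queries and gives $|U|\le n^{4/5}$ and $|S|\le\Psi n^{3/5}$. Now apply Lemma 5 with $k=2$, using $D_2(|U|)=O(|U|^{3/2})$ from [6]. This finds a king with $\Psi n^{7/5}+O(n^{6/5})$ further queries. ∎

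## 5. Optimal exponents for $k\ge3$

This section is independent of Sections 3 and 4. It uses the following published result.

**Theorem (Lachish, Reidl and Trehan [5]).** A deterministic algorithm with $\widetilde O(N^{4/3})$ queries finds, in any $N$-vertex tournament, a vertex that reaches at least $(1/2+2/17)N$ vertices within two steps.

We need only that this fraction exceeds $0.61$.

The queried arcs alone already witness the guarantee. To see this, measure distances from the output vertex in the digraph of queried arcs. Orient each unqueried pair from the farther vertex to the nearer one, breaking ties arbitrarily. This changes none of these distances, and the algorithm gives the same output on the resulting tournament.

The next lemma is an application of boosting by multiplicative weights [8].

**Lemma 12.** Let $\ell=\lceil1000\ln n\rceil$. In a tournament with $1\le b\le n$ vertices, $b^{4/3}(\ln n)^{O(1)}$ queries suffice to find a list of $\ell$ vertices, with repetitions allowed, such that every vertex is reachable within two steps from at least $0.56\ell$ entries.

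*Proof.* Let $\pi$ be any distribution on the vertices. Replace each vertex $v$ by $\lfloor100b\,\pi(v)\rfloor$ copies. Orient pairs of copies of different vertices as in the original tournament, and pairs of copies of the same vertex in a fixed way. The new tournament has between $99b$ and $100b$ vertices, and each query to it costs at most one real query.

Apply the theorem above and project the paths back to the original vertices. We obtain a vertex, together with a known set that it reaches within two steps, whose $\pi$-measure is at least $0.61\cdot0.99>0.6$.

Now give every vertex weight 1 and perform $\ell$ rounds. In each round, apply this procedure to the normalized weights and append its output to the list. Then multiply the weights in the known reached set by $e^{-0.1}$.

Each round multiplies the total weight by at most $1-0.6(1-e^{-0.1})\le e^{-0.057}$. A vertex reached in $t$ rounds therefore satisfies $e^{-0.1t}\le ne^{-0.057\ell}$. Hence $t\ge0.57\ell-10\ln n\ge0.56\ell$. ∎

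We also need a standard disperser.

**Lemma 13.** Let $q=\lceil n^{4/7}\rceil$. There are nonempty sets $V_1,\dots,V_q\subseteq V$, each of size $O(n^{3/7}\ln n)$, such that the union of any $q/11$ or more of them misses fewer than $q$ vertices.

*Proof.* Give each vertex $\lceil33\ln n\rceil$ independent uniform labels from $\{1,\dots,q\}$. Let $V_j$ consist of the vertices that receive label $j$. By the Chernoff bounds, the size conditions hold with probability $1-o(1)$.

A vertex avoids a fixed set of at least $q/11$ labels with probability at most $n^{-3}$. So the covering condition fails with probability at most $2^qn^qn^{-3q}=o(1)$. ∎

**Proof of Theorem 2.** First let $k=3$. Apply Lemma 12 to each $V_j$. This costs
$$\widetilde O\big(q\,(n^{3/7})^{4/3}\big)=\widetilde O(n^{8/7})$$
queries. Then query all pairs of listed vertices, at a cost of at most $(q\ell)^2=\widetilde O(n^{8/7})$.

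By averaging, some listed vertex $c$ satisfies $c\succeq v$ for at least half of the $q\ell$ entries $v$, counted with multiplicity. Let $S$ be the set of listed vertices $v$ with $c\succeq v$.

Call an index $j$ *good* if more than $0.45\ell$ entries of the list for $V_j$ lie in $S$. The fraction $\phi$ of good indices satisfies $\phi+0.45(1-\phi)\ge1/2$, so $\phi\ge1/11$. Since $0.45+0.56>1$, every vertex of a good $V_j$ is reachable from $S$ within two steps.

By Lemma 13, the set $U$ of vertices outside all good sets $V_j$ has size less than $q$. Lemma 5 with $k=3$ now finds a 3-king with at most $q^2\ell+q^2$ further queries. Thus $D_3(n)=\widetilde O(n^{8/7})$.

For $k\ge4$ we use induction, with the dominating-set reduction of [2]. Put $a=2^{k-1}-1$ and $b=\lceil n^{1/(2a+1)}\rceil$. Partition $V$ into $\lceil n/b\rceil$ parts of size at most $b$, and query all pairs within each part.

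In each part, repeatedly select a vertex of maximum out-degree among the remaining vertices, and remove it together with its out-neighbours. Each selection removes at least half of what remains, so at most $1+\log_2b$ vertices are selected per part. Every vertex is either selected or beaten by a selected vertex. A $(k-1)$-king of the selected vertices is therefore a $k$-king of the whole tournament.

By the induction hypothesis,
$$D_k(n)\le nb+\widetilde O\big((n/b)^{1+1/a}\big)=\widetilde O\big(n^{1+1/(2a+1)}\big).$$
Since $2a+1=2^k-1$, this completes the proof. ∎
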